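\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\tvr}{\tilde\varrho}
\newcommand{\vu}{{\bf u}}
\newcommand{\tvu}{\tilde{\bf u}}
\newcommand{\vv}{{\bf v}}
\newcommand{\vU}{{\bf U}}
\newcommand{\vn}{{\bf n}}
\newcommand{\bfphi}{\boldsymbol{\varphi}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\Ds}{\mathbb{D}_x}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\fR}{\mathfrak{R}}
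\newcommand{\fE}{\mathfrak{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\D}{{\rm d}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\intO}[1]{\int_\Omega #1\dx}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\ep}{\varepsilon}

\title{Inevitable vacuum in models of compressible viscous fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that no choice of generalized solution keeps a three--dimensional compressible viscous fluid free of vacuum. For the isentropic pressure with $1<\gamma<3$, and for a class of viscous stresses containing the Newtonian one, we find finite energy data with density bounded below for which \emph{every} renormalized weak or dissipative solution has a vacuum set of positive measure at almost all small times. There is no external force, no symmetry is imposed on the solution, and such data are dense.

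We also prove that non--negative solutions of the equation of continuity are renormalized well below the DiPerna--Lions exponent, without any bound on the divergence of the velocity. For the Navier--Stokes system, renormalization is therefore automatic if $\gamma\geq 4/3$ in three dimensions, and for all $\gamma>1$ in two dimensions.
\end{abstract}

\tableofcontents

\section{Introduction}\label{P}

The density $\vr=\vr(t,x)$ and the velocity $\vu=\vu(t,x)$ of a barotropic viscous fluid obey two balance laws:
\begin{itemize}
\item {\bf conservation of mass}
\begin{equation}\label{P1}
\partial_t\vr+\Div(\vr\vu)=0;
\end{equation}
\item {\bf balance of linear momentum}
\begin{equation}\label{P2}
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\Grad p(\vr)=\Div\bS .
\end{equation}
\end{itemize}
We close the system by the {\bf constitutive relations}
\begin{equation}\label{P3}
p(\vr)=a\vr^\gamma,\qquad \bS=\partial F(\Ds\vu),\qquad \Ds\vu=\tfrac12(\Grad\vu+\Grad\vu^t),
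\end{equation}
where $F$ is a convex potential. An isotropic quadratic $F$ gives the Navier--Stokes system. The fluid fills a bounded domain $\Omega\subset R^3$ with outer normal $\vn$, and we impose the {\bf boundary and initial conditions}
\begin{equation}\label{P4}
\vu|_{\partial\Omega}=\vu_B,\quad \vr|_{\Gamma_{\rm in}}=\vr_B,\quad \vr(0,\cdot)=\vr_0,\quad \vr\vu(0,\cdot)=\vr_0\vu_0 .
\end{equation}
Here $\Gamma_{\rm in}$ is the part of $\partial\Omega$ on which $\vu_B\cdot\vn<0$, and $\Gamma_{\rm out}$ is its complement. The no--slip case $\vu_B=0$ is included.

Global weak solutions of the Navier--Stokes system were obtained by Lions \cite{Li} for $\gamma\geq 9/5$, and by Feireisl, Novotn\'y, and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. Recent preprints reach $\gamma>4/3$ on the torus \cite{HPZ} and $\gamma>9/8$ on the whole space \cite{LZ}. For general $F$ and general boundary data, Abbatiello, Feireisl, and Novotn\'y \cite{AFN} introduced \emph{dissipative solutions}, which allow for a Reynolds defect in \eqref{P2}. They proved global existence. They also proved compatibility and weak--strong uniqueness, both under the hypothesis that the regular solution has strictly positive density.

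All these existence theories give only $\vr\geq0$, even if $\inf\vr_0>0$. As the equations are derived for a non--dilute fluid, it is a basic question whether they create vacuum. In one space dimension they do not, see Hoff and Smoller \cite{HS}. For spherically symmetric flows, the construction of Hoff \cite{Ho} leaves room for a cavity at the center, see also Xin and Yuan \cite{XY}. Novotn\'y and Pokorn\'y \cite{NP} studied the evolution of possible vacuum regions in general weak solutions, and Akramov et al.\ \cite{ADSW} list their spontaneous appearance as an outstanding open question.

Uniqueness of weak solutions is not known, so a single solution with a cavity would not settle the matter. Another solution with the same data, produced by a different approximation or selection, might stay positive. We rule this out. Our results are the following.

\begin{itemize}
\item {\bf Renormalization.} In Section \ref{N}, we prove that any non--negative solution of \eqref{P1} in $d$ dimensions, with $\Grad\vu\in L^q$ and $\vr\in L^\beta$, $\beta>1$, is renormalized provided
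\[
\frac1q+\frac{d-1}{d\beta}\leq1
\]
(Theorem \ref{NT}). The theory of DiPerna and Lions \cite{DL} requires $\frac1q+\frac1\beta\leq1$.

\item {\bf Formation of vacuum.} In Section \ref{V}, we exhibit data with $\inf\vr_0>0$ and $\sqrt{\vr_0},\vu_0\in W^{1,2}(\Omega)$ such that every renormalized dissipative solution satisfies
\[
\frac{\big|\{|x|<t^\alpha\,:\,\vr(t,x)>0\}\big|}{\big|\{|x|<t^\alpha\}\big|}\leq Ct^\vartheta\quad\mbox{for a.a. small } t>0,
\]
with $\alpha,\vartheta>0$ (Theorem \ref{VT}). This holds for $1<\gamma<3$, for all Newtonian viscosities, and for a range of shear--thinning fluids. For Newtonian fluids with $\gamma\geq4/3$, the word ``renormalized'' can be omitted.

\item {\bf Stability and density.} The estimate is stable in the energy topology, and the data producing vacuum are dense (Corollary \ref{VC}).
\end{itemize}

The initial density in our construction is unbounded near one point. We do not claim that exact vacuum forms from smooth data, see Section \ref{D}.

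The proof compares an arbitrary dissipative solution with a self--similar Euler flow in which a cavity opens at the origin. Up to time reversal, flows of this type go back to Hunter \cite{Hu} and Lazarus \cite{La}; see \cite{JT,Ki} for recent rigorous constructions by phase plane methods. We need a profile whose rate of compression is explicitly small, and we construct it in Section \ref{S}. The idea that viscosity is of lower order along suitable self--similar Euler flows underlies the implosion theorem of Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS}.

The comparison uses the relative energy of \cite{AFN,FJN}, adapted in Section \ref{R} to a reference flow with vacuum; see \cite{FN,GJW} for other such adaptations. Smallness of the relative energy only says that the density in the cavity is small. To get exact vacuum, we show that the relative \emph{dissipation} is much smaller than the dissipation of the reference flow inside the cavity. The velocity then follows the expansion of the cavity so closely that only a small part of its volume can be reached by the fluid.

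The exponent in Theorem \ref{NT} first appeared in the uniqueness theory of Bru\`e, Colombo, and De Lellis \cite{BCD}, which uses particle trajectories and a bounded divergence. Bru\`e, Colombo, and Kumar \cite{BCK} showed that it is optimal for uniqueness. A bound on the divergence is not available for compressible fluids, and our argument is a direct commutator estimate.

\section{Weak formulation}\label{W}

Let $\Omega\subset R^3$ be a bounded Lipschitz domain, and let $\vu_B$, $\vr_B$ be of class $C^2$ on $R^3$, with $\inf\vr_B>0$. We write $B(r)=\{|x|<r\}$ and $q'=q/(q-1)$. The traceless part of a matrix $\bD$ is $\bD^0$. The symbols $\lesssim$, $\approx$ refer to positive constants that depend neither on the solution nor on time.

\subsection{Structural hypotheses}

\subsubsection{Pressure}

We assume
\begin{equation}\label{W1}
p(\vr)=a\vr^\gamma,\quad a>0,\quad 1<\gamma<3,\qquad\mbox{and set}\quad P(\vr)=\frac{p(\vr)}{\gamma-1}.
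\end{equation}

\subsubsection{Viscous stress}

Let $F:R^{3\times3}_{\rm sym}\to[0,\infty)$ be of class $C^2$, with $F(0)=0$, and let
\begin{equation}\label{W2}
\begin{gathered}
|\partial^2F(\bD)|\lesssim(1+|\bD|)^{q-2},\qquad \frac{\gamma+3}{2\gamma}<q\leq2,\\
F(\bD+\mathbb{B})-F(\bD)-\partial F(\bD):\mathbb{B}\gtrsim(1+|\bD|+|\mathbb{B}^0|)^{q-2}|\mathbb{B}^0|^2 .
\end{gathered}
\end{equation}
Note that $q>1$, that $q=2$ is always allowed, and that $|\partial F(\bD)|\lesssim(1+|\bD|)^{q-1}$. Examples are the Newtonian potential with positive shear viscosity and non--negative bulk viscosity, any positive definite quadratic form, and
\[
F(\bD)=\big(1+|\bD^0|^2+\lambda|{\rm tr}\,\bD|^2\big)^{q/2}-1,\qquad\lambda>0.
\]

The function
\[
A(z)=(1+z)^{q-2}z^2\approx\min\{z^2,z^q\},\qquad z\geq0,
\]
is convex and increasing, and $k^qA(z)\leq A(kz)\leq k^2A(z)$ for $k\geq1$. For such functions, the trace--free Korn inequality of Breit, Cianchi, and Diening \cite[Theorem 3.1]{BrCiDi} gives the second of the estimates
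\begin{equation}\label{W3}
\intO{A\Big(\frac{|\vv|}{|x|}\Big)}\lesssim\intO{A(|\Grad\vv|)}\lesssim\intO{A(|(\Ds\vv)^0|)},\qquad\vv\in W^{1,q}_0(\Omega;R^3).
\end{equation}
The first one is proved in the Appendix.

\subsection{Field equations}

We follow \cite{AFN}. The equation of continuity takes the form
\begin{equation}\label{W4}
\Big[\intO{\vr\varphi}\Big]_{t=0}^{t=\tau}+\int_0^\tau\!\!\int_{\partial\Omega}\varphi\vr\,\vu_B\cdot\vn\,\D S_x\dt=\int_0^\tau\!\!\intO{\big[\vr\partial_t\varphi+\vr\vu\cdot\Grad\varphi\big]}\dt
\end{equation}
for $\varphi\in C^1([0,T]\times\Ov\Omega)$, where $\vr=\vr_B$ on $\Gamma_{\rm in}$. The momentum balance is
\begin{equation}\label{W5}
\begin{split}
\Big[\intO{\vr\vu\cdot\bfphi}\Big]_{t=0}^{t=\tau}&=\int_0^\tau\!\!\intO{\big[\vr\vu\cdot\partial_t\bfphi+(\vr\vu\otimes\vu+p(\vr)\bI-\bS):\Grad\bfphi\big]}\dt\\
&\quad+\int_0^\tau\!\!\int_{\Ov\Omega}\Grad\bfphi:\D\fR\dt
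\end{split}
\end{equation}
for $\bfphi\in C^1([0,T]\times\Ov\Omega;R^3)$ vanishing on $\partial\Omega$.

\subsection{Energy inequality and defects}

With $F^*$ the conjugate of $F$, we require, for a.a.\ $\tau$,
\begin{equation}\label{W6}
\begin{split}
&\Big[\intO{\Big(\tfrac12\vr|\vu-\vu_B|^2+P(\vr)\Big)}\Big]_{t=0}^{t=\tau}+\int_{\Ov\Omega}\D\fE(\tau)\\
&\quad+\int_0^\tau\!\!\intO{\big[F(\Ds\vu)+F^*(\bS)\big]}\dt+\int_0^\tau\!\!\int_{\partial\Omega}P(\vr)\vu_B\cdot\vn\,\D S_x\dt\\
&\leq\int_0^\tau\!\!\intO{\Big[(\bS-p(\vr)\bI):\Grad\vu_B-\vr(\vu-\vu_B)\cdot(\vu\cdot\Grad\vu_B)\Big]}\dt-\int_0^\tau\!\!\int_{\Ov\Omega}\Grad\vu_B:\D\fR\dt .
\end{split}
\end{equation}
The defects $\fR$ and $\fE$ are bounded in time with values in the measures on $\Ov\Omega$. They are linked by
\begin{equation}\label{W7}
\fR=\fR_c+\fR_p\bI,\qquad \tfrac12{\rm tr}[\fR_c]+\frac{\fR_p}{\gamma-1}\leq\fE,
\end{equation}
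where $\fR_c$ is symmetric and positive semi--definite, and $\fR_p\geq0$ is scalar.

\begin{Definition}[{\bf Dissipative solution}]\label{WD}
A pair $[\vr,\vu]$ is a \emph{dissipative solution} of \eqref{P1}--\eqref{P4} in $(0,T)\times\Omega$ if
\begin{itemize}
\item $0\leq\vr\in C_{\rm weak}([0,T];L^\gamma(\Omega))\cap L^\gamma(0,T;L^\gamma(\partial\Omega;|\vu_B\cdot\vn|\D S_x))$;
\item $\vr\vu\in C_{\rm weak}([0,T];L^{\frac{2\gamma}{\gamma+1}})$, $\vr|\vu|^2\in L^\infty(0,T;L^1)$, and $\vu-\vu_B\in L^q(0,T;W^{1,q}_0)$;
\item \eqref{W4}--\eqref{W7} hold for some $\fR$, $\fE$, and some symmetric $\bS\in L^1$.
\end{itemize}
It is called \emph{renormalized} if
\begin{equation}\label{W8}
\partial_tb(\vr)+\Div(b(\vr)\vu)+(\vr b'(\vr)-b(\vr))\Div\vu=0
\end{equation}
in the sense of distributions in $(0,T)\times\Omega$, for all $b\in C^1[0,\infty)$ with $b'$ compactly supported.
\end{Definition}

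\begin{Remark}\label{WR}
The definition in \cite{AFN} relates ${\rm tr}[\fR]$ and $\fE$ up to unspecified constants. We need the natural constants \eqref{W7}, because they enter an exponent in Gronwall's lemma. The solutions constructed in \cite[Section 3]{AFN} for arbitrary finite energy data satisfy \eqref{W7}, with $\fR_c$ and $\fR_p$ the defects of the convective term and of the pressure. Finite energy weak solutions correspond to $\fR=0$, $\fE=0$, $\bS=\partial F(\Ds\vu)$.
\end{Remark}

\section{Renormalization}\label{N}

In this section, $\Omega$ is any open subset of $R^d$, $d\geq2$. Let $\vr\geq0$ solve \eqref{P1} in the sense of distributions, where, locally in $(0,T)\times\Omega$,
\begin{equation}\label{N1}
\vr\in L^\beta,\quad \vu,\Grad\vu\in L^q,\quad \vr\vu\in L^1,\qquad 1<q<\infty,\quad\beta>1,\quad\beta\geq\frac{d-1}{d}q' .
\end{equation}
The point is that the commutator has to be estimated only where the mollified density is bounded. Since $\vr\geq0$, this controls the mass of the surrounding balls.

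\subsection{Regularization}

Fix a compact interval $I\subset(0,T)$ and $0\leq\chi\in C_c^\infty(\Omega)$, and put $r=\chi\vr$. After cutting $\vu$ off away from ${\rm supp}\,\chi$, we may assume that it is compactly supported in a fixed ball $\mathcal{B}$. Then
\[
\partial_tr+\Div(r\vu)=g\equiv\vr\vu\cdot\Grad\chi\in L^1(I\times R^d).
\]
We use the kernel $\eta(x)=c\exp(-\sqrt{1+|x|^2})$ of unit mass, for which $|\nabla\eta|\leq\eta\approx e^{-|x|}$. Set $\eta_\nu=\nu^{-d}\eta(\cdot/\nu)$ and $r_\nu=\eta_\nu*r$. We obtain
\begin{equation}\label{N2}
\begin{gathered}
\partial_tr_\nu+\Div(r_\nu\vu)=\eta_\nu*g+\mathcal{C}_\nu[\vu],\\
\mathcal{C}_\nu[\vu](x)=r_\nu\Div\vu+\int_{R^d}\nabla\eta_\nu(x-y)\cdot(\vu(x)-\vu(y))\,r(y)\,\D y .
\end{gathered}
\end{equation}

\subsection{Commutator estimate}

Let $M$ be the Hardy--Littlewood maximal operator in $x$. Fix a time and a point $x$ with $r_\nu(x)\leq L$. Let $B_j$ be the ball of radius $j\nu$ centered at $x$, and let $\mu_j=\int_{B_j}r$. Then
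\begin{equation}\label{N3}
\mu_j\lesssim L\nu^de^j,\qquad\mu_j\lesssim(j\nu)^dMr(x),\qquad|\nabla\eta_\nu(x-y)|\lesssim\nu^{-d-1}\sum_{j\geq1}e^{-j}1_{B_j}(y).
\end{equation}
For a.a.\ $x$ and a.a.\ $y\in B_j$, comparison of both values with the mean of $\vu$ over $B_j$ gives
\[
|\vu(x)-\vu(y)|\lesssim j\nu\,M|\Grad\vu|(x)+\int_{B_j}\frac{|\Grad\vu(z)|}{|y-z|^{d-1}}\,\D z .
\]
Next we use Hedberg's argument \cite{He}. Splitting the integral at $|y-z|=\delta$ and optimizing in $\delta$, we find
\[
\int_{B_j}\frac{r(y)}{|y-z|^{d-1}}\,\D y\lesssim\inf_{\delta>0}\big(\delta Mr(z)+\delta^{1-d}\mu_j\big)\lesssim\mu_j^{1/d}f(z),\qquad f=(Mr)^{1-1/d}.
\]
Together with the second bound in \eqref{N3}, this yields
\[
\int_{B_j}|\vu(x)-\vu(y)|r(y)\,\D y\lesssim\mu_j^{1/d}\Big[(j\nu)^df(x)M|\Grad\vu|(x)+\int_{B_j}f|\Grad\vu|\,\D z\Big].
\]
Moreover $r_\nu(x)\lesssim L^{1/d}f(x)$. By the remaining two bounds in \eqref{N3},
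\[
|\mathcal{C}_\nu[\vu](x)|\lesssim L^{1/d}\sum_{j\geq1}j^de^{-j(1-1/d)}\Big[f(x)M|\Grad\vu|(x)+\frac1{|B_j|}\int_{B_j}f|\Grad\vu|\,\D z\Big].
\]
The numerical series converges since $d\geq2$. By \eqref{N1} and the maximal theorem, $f\in L^{q'}(I\times\mathcal{B})$. Integrating, we arrive at
\begin{equation}\label{N4}
\int_I\int_{\mathcal{B}\cap\{r_\nu\leq L\}}|\mathcal{C}_\nu[\vu]|\dx\dt\lesssim L^{1/d}\|f\|_{L^{q'}(I\times\mathcal{B})}\|\Grad\vu\|_{L^q(I\times\mathcal{B})},
\end{equation}
uniformly in $\nu$.

\subsection{Conclusion}

Estimate \eqref{N4} does not use the equation, and $\mathcal{C}_\nu$ is linear in $\vu$. For a smooth field supported in $\mathcal{B}$, the commutator tends to zero in $L^1$ by the classical Friedrichs lemma, because $r\in L^1$. Approximating $\vu$ by such fields in $L^q(I;W^{1,q})$, we see that the left--hand side of \eqref{N4} tends to zero as $\nu\to0$.

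Now multiply \eqref{N2} by $b'(r_\nu)$, where ${\rm supp}\,b'\subset[0,L]$. The commutator disappears in the limit. The other terms converge, since $r_\nu\to r$ and $\eta_\nu*g\to g$ in $L^1$. We get \eqref{W8} in the interior of $\{\chi=1\}$, and $\chi$ was arbitrary. This proves our first theorem.

\begin{Theorem}[{\bf Automatic renormalization}]\label{NT}
Every non--negative distributional solution of \eqref{P1} in the class \eqref{N1} satisfies \eqref{W8}.

In particular, every dissipative solution in the sense of Definition \ref{WD} is renormalized if $q\geq\frac{3\gamma}{3\gamma-2}$. Every finite energy weak solution of the Navier--Stokes system is renormalized if $d=3$, $\gamma\geq\frac43$, or if $d=2$, $\gamma>1$.
\end{Theorem}

\section{Self--similar cavity}\label{S}

\subsection{Similarity variables}

Put $\ell=\frac2{\gamma-1}>1$ and, for $\ep>0$, $\alpha=\frac1{1+\ep}$. We write the Euler system in terms of the velocity $\vU$ and the enthalpy $H=P'(\vr)$,
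\begin{equation}\label{S1}
\partial_t\vU+\vU\cdot\Grad\vU+\Grad H=0,\qquad\partial_tH+\vU\cdot\Grad H+(\gamma-1)H\Div\vU=0 .
\end{equation}
In the region $|x|>t^\alpha$ we look for a solution
\begin{equation}\label{S2}
\vU=\alpha w(\xi)\frac xt,\qquad H=\frac{\ell\alpha^2}2Z(\xi)\frac{|x|^2}{t^2},\qquad\xi=\log\frac{|x|}{t^\alpha},
\end{equation}
with $w(0)=1$, $Z(0)=0$. With $y=1-w$, system \eqref{S1} becomes
\[
yy'+\tfrac\ell2Z'=w(y+\ep)-\ell Z,\qquad\tfrac\ell2yZ'+Zy'=Z(3w-\ell\ep-\ell y).
\]
Introduce
\[
K=Z-y^2,\qquad Q=\ep(w+\ell y)-2wy=2(y-y_0)(y-y_1).
\]
Off the sonic line $K=0$, the two equations are equivalent to
\begin{equation}\label{S3}
y'=3w-\ell\ep-\frac{yQ}K,\qquad Z'=2Z\Big(\frac Q{\ell K}-1\Big).
\end{equation}
Along solutions, the quantity $V=1-y^2-\ell Z=2w-w^2-\ell Z$ satisfies
\begin{equation}\label{S4}
V'=-2\big(w(y+\ep)-\ell Z\big)=-(1+\ep)V+(1-\ep)(w^2+\ell Z).
\end{equation}
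The eigenvalues of $\Ds\vU$ are $\alpha w/t$, counted twice, and $\alpha(w-y')/t$.

Let $w_0=1-y_0$. For $\ep=\ep_*\equiv\frac1{\ell+1}$ we have
\begin{equation}\label{S5}
y_0=\ep_*<\tfrac12=y_1,\qquad\ell\ep_*=w_0,\qquad\frac1\ell=\frac{y_0}{w_0}<2y_0 .
\end{equation}
Below we need finitely many strict inequalities between continuous functions on compact sets, all depending continuously on $\ep$. They are marked by $(*)$. We verify them for $\ep=\ep_*$ by means of \eqref{S5}, so they remain true for $\ep$ close to $\ep_*$. We fix such an $\ep>\ep_*$, for which also $0<y_0<y_1<1$ and
\begin{equation}\label{S6}
\ep<\tfrac12,\qquad\ell\ep<1,\qquad1<\omega<\tfrac32\alpha,\qquad\mbox{where}\quad\omega=(\ell+2)\ep\alpha .
\end{equation}
This is possible because $\omega$ increases with $\ep$, while at $\ep_*$ we have $\omega=1$ and $\alpha=\frac{\gamma+1}{2\gamma}>\frac23$. Since $\alpha<\frac{\gamma+1}{2\gamma}$ for our $\ep$, hypothesis \eqref{W2} gives
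\begin{equation}\label{S7}
3\alpha-1\leq\kappa<2,\qquad\mbox{where}\quad\kappa=3\alpha+1-q .
\end{equation}

\subsection{The subsonic region}

For $0<y<y_0$ define $m$ by $K=my(y_0-y)$, and let $k=Z/y=y+m(y_0-y)$. Then $yQ/K=2(y_1-y)/m$, and \eqref{S3} gives
\[
\begin{gathered}
my(y_0-y)\,m'=G(y,m),\\
G(y,m)=2k\Big(\frac{2(y_1-y)}\ell-my\Big)-\big(k+(1-m)y\big)\Big(m(3w-\ell\ep)-2(y_1-y)\Big).
\end{gathered}
\]
If $m_0>0$ is small, the first large bracket is positive and the second is negative. Hence $G(y,m_0)>0$ on $[0,y_0]$. We claim that
\[
G(y,\tfrac54)<0\quad\mbox{on }[0,y_0].\eqno(*)
\]
For $\ep=\ep_*$, $m=\frac54$, the second bracket equals $\Psi=\frac32+\frac54y_0-\frac74y>0$, and $k\geq y_0$. Therefore
\[
-\frac Gk\geq\Big(1-\frac y{4y_0}\Big)\Psi+\frac52y-4y_0(1-2y)\geq\frac32-\frac{11}4y_0+y\Big(\frac7{16}+8y_0-\frac3{8y_0}\Big).
\]
The last expression is affine in $y$. It exceeds $\frac18$ at $y=0$, and it equals $\frac98-\frac{37}{16}y_0+8y_0^2>0$ at $y=y_0$. This proves the claim. Thus solutions cannot leave the lens
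\[
\mathcal{L}=\{0<y<y_0,\ m_0<m<\tfrac54\}
\]
through its two arcs as $\xi$ increases.

Multiplying the right--hand sides of \eqref{S3} by $K$, we get a polynomial vector field. Its linear part at $(y,Z)=(0,0)$ is $\big(-\ep y+(3-\ell\ep)Z,\ 2\ep Z/\ell\big)$, so the origin is a saddle. As $\ep=2y_0y_1$, the unstable direction is
\[
Z=m_*y_0y,\qquad m_*=\frac{2y_1(1+2/\ell)}{3-\ell\ep}.
\]
Since $G(0,m)=my_0(3-\ell\ep)(m_*-m)$, we have $m_0<m_*<\frac54$. Hence a branch of the unstable manifold enters $\mathcal{L}$. Along it, $K$ decays exponentially towards the origin in the time of the polynomial field. So the origin corresponds to a finite value of $\xi$, which we take to be $0$.

In $\Ov{\mathcal{L}}$ we have $Z\leq\frac54y_0y$, and
\[
w(y+\ep)-\ell Z>0,\eqno(*)
\]
since for $\ep=\ep_*$ the left--hand side is at least $w_0(y_0-y/4)$. By \eqref{S4}, $V'\leq-c<0$, so the solution exists in $\mathcal{L}$ only on a finite interval $(0,\xi_s)$. Its derivatives are bounded there. It therefore has a limit at $\xi_s$, at which $K=0$. As $V$ decreases, this limit is the sonic point $(y_0,y_0^2)$.

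Furthermore,
\[
c\xi\leq1-V\lesssim y,\qquad c(\xi_s-\xi)\leq V-V(\xi_s)\lesssim y_0-y .
\]
Consequently
\begin{equation}\label{S8}
Z\gtrsim\xi,\qquad K\gtrsim\xi(\xi_s-\xi)\qquad\mbox{on }(0,\xi_s).
\end{equation}
Finally,
\[
w-y'=\frac{2(y_1-y)}m+\ell\ep-2w\geq\frac85(y_1-y)+\ell\ep-2w>-\frac34,\eqno(*)
\]
because for $\ep=\ep_*$ the lower bound is $-\frac15-y_0+\frac25y>-\frac7{10}$.

\subsection{The supersonic region}

Let $n_0=y_0^2/w_0^2$, and consider the wedge
\[
\mathcal{W}=\{y_0<y<1,\ n_0w^2<Z<y_0^2\}.
\]
Here $-K\geq y^2-y_0^2$. Thus $Q/K$ is bounded, and
\[
\frac QK\leq\frac{y_1-y_0}{y_0},\qquad\mbox{where}\quad\frac{y_1-y_0}{y_0}<\frac\ell2.\eqno(*)
\]
Indeed, the last quotient equals $(\ell-1)/2$ for $\ep=\ep_*$. It follows that $Z'\leq-Z$. Next, \eqref{S3} gives
\[
\Big(\frac Z{w^2}\Big)'=\frac{2Z}{\ell wK}\Big[\ep-2y+\ell(2w-\ell\ep)\frac Z{w^2}\Big].
\]
On the arc $Z=n_0w^2$, the bracket is strictly decreasing in $y$ and vanishes at the sonic point. As $K<0$, solutions cannot leave through this arc. At the sonic point,
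\[
V=1-(1+\ell)y_0^2>0,\eqno(*)
\]
the value for $\ep=\ep_*$ being $w_0$. By \eqref{S4}, $e^{(1+\ep)\xi}V$ is non--decreasing. Hence $w\geq V/2>0$ along any solution starting near the sonic point.

Such solutions, started in $\mathcal{W}$ at $\xi=\xi_s$, therefore stay in $\mathcal{W}$ for all $\xi>\xi_s$. They are uniformly Lipschitz and satisfy
\begin{equation}\label{S9}
-K\geq y_0^2-Z\geq y_0^2\big(1-e^{-(\xi-\xi_s)}\big).
\end{equation}
Let the starting points tend to $(y_0,y_0^2)$. By the Arzel\`a--Ascoli theorem and \eqref{S9}, we obtain a Lipschitz solution of \eqref{S3} on $(\xi_s,\infty)$. It issues from the sonic point, lies in $\Ov{\mathcal{W}}$, and has $w>0$.

To bound the compression, write $-K=(y-y_0)(y+y_0+e)$, where $0\leq e\leq2y_0^2/w_0$. Then $|K|(w-y'+\frac34)$ equals $y-y_0$ times
\[
2y(y_1-y)+(y+y_0+e)\big(\ell\ep-2w+\tfrac34\big)>0.\eqno(*)
\]
Indeed, for $\ep=\ep_*$ this expression is
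\[
\frac{3y-y_0}4+y_0(y-y_0)+e\big(2y-y_0-\tfrac14\big)\geq\frac{y_0}2-4y_0^2\big(\tfrac14-y_0\big)_+\geq\frac7{16}y_0 .
\]
So $w-y'\geq-\frac34$ in this region as well.

Since $n_0w^2\leq Z$ and $Z'\leq-Z$, both $w$ and $Z$ decay exponentially. Then \eqref{S3} gives $Z'/Z=-2(1+\ep)+O(w+Z)$. Using also \eqref{S4}, we conclude that
\begin{equation}\label{S10}
e^{2(1+\ep)\xi}Z\quad\mbox{and}\quad e^{(1+\ep)\xi}w\quad\mbox{have finite positive limits as }\xi\to\infty .
\end{equation}

\subsection{Conclusion}

We have constructed Lipschitz functions $w$, $Z$ on $[0,\infty)$, smooth except at $0$ and $\xi_s$. Near $(w,Z)=(0,0)$, the right--hand sides of \eqref{S3} are smooth and vanish at that point. Hence $|w'|+|w''|\lesssim w$ and $|Z'|\lesssim Z$ for large $\xi$. For bounded $\xi$, differentiation of \eqref{S3} gives $|w''|\lesssim1/|K|$, and $|K|$ is estimated from below by \eqref{S8}, \eqref{S9}.

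We extend \eqref{S2} to the cavity by
\begin{equation}\label{S11}
\vU=\alpha\frac xt,\qquad H=\frac{\alpha(1-\alpha)}{2t^2}\big(|x|^2-t^{2\alpha}\big)\qquad\mbox{for }|x|\leq t^\alpha .
\end{equation}
The enthalpy is negative there, and it is chosen so that the first equation in \eqref{S1} holds. Moreover, $\partial_tH+\vU\cdot\Grad H=-2(1-\alpha)H/t$ in the cavity. Since $e^{-(1+\ep)\xi}=t|x|^{-1/\alpha}$, the results of this section translate as follows.

\begin{Proposition}[{\bf Expanding cavity}]\label{SP}
Let $1<\gamma<3$. The functions \eqref{S2}, \eqref{S11} are locally Lipschitz in $(0,\infty)\times R^3$ and have the following properties.
\begin{itemize}
\item[(a)] System \eqref{S1} holds a.e.\ for $|x|>t^\alpha$. For $|x|<t^\alpha$ its first equation holds, $H\leq0$, and $\partial_tH+\vU\cdot\Grad H\geq0$.
\item[(b)] Almost everywhere,
\[
\Ds\vU\geq-\frac{3\alpha}{4t}\bI,\qquad\Div\vU\geq-\frac{3\alpha}{4t},\qquad|\Grad\vU|\lesssim\frac1t,\qquad|\vU|^2+|H|\lesssim|x|^{-2\ep}.
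\]
\item[(c)] For $|x|>t^\alpha$, $\xi\neq\xi_s$,
\[
\begin{gathered}
H\gtrsim\min\{1,\xi\}|x|^{-2\ep},\qquad|\Ds\vU|\approx|x|^{-1/\alpha},\qquad|\Grad^2\vU|\lesssim\frac{|x|^{-1-1/\alpha}}{\min\{1,\xi,|\xi-\xi_s|\}},\\
|x|^\ep|\partial_t\vU|+|x|^{2\ep}|\partial_tH|+|x|^\ep|\Grad H|\lesssim|x|^{-1/\alpha}.
\end{gathered}
\]
\item[(d)] As $t\to0$, $\vU\to c_1|x|^{-1-\ep}x$ and $H\to c_2|x|^{-2\ep}$ for $x\neq0$, where $c_1,c_2>0$.
\end{itemize}
\end{Proposition}

\section{Relative energy}\label{R}

We describe the reference state by a velocity $\tvu$ and an enthalpy $h$ \emph{of arbitrary sign}. Let
\[
P^*(h)=\sup_{z\geq0}\big(hz-P(z)\big),\qquad\tvr=(P^*)'(h)=\Big(\frac{\gamma-1}{a\gamma}h_+\Big)^{\ell/2},
\]
so that $P^*(h)=p(\tvr)$. For a dissipative solution $[\vr,\vu]$ we set $\vv=\vu-\tvu$ and
\[
\E=\tfrac12\vr|\vv|^2+P(\vr)-h\vr+P^*(h)\geq0,\qquad Y(t)=\intO{\E}+\int_{\Ov\Omega}\D\fE(t).
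\]
By $Y_0$ we denote $\intO{\E}$ evaluated at the initial data. The residuals of the Euler system are
\[
\mathcal{M}=\partial_t\tvu+\tvu\cdot\Grad\tvu+\Grad h,\qquad\mathcal{N}=\partial_th+\tvu\cdot\Grad h+(\gamma-1)h_+\Div\tvu .
\]
We assume that
\begin{equation}\label{R1}
\tvu|_{\partial\Omega}=\vu_B,\quad h|_{\Gamma_{\rm in}}=P'(\vr_B),\qquad\Ds\tvu\geq-\lambda(t)\bI,\quad\Div\tvu\geq-\lambda(t),
\end{equation}
with $\lambda\geq0$ continuous.

\medskip\noindent{\bf Step 1:}
Let $h$, $\tvu$ be of class $C^1$. As in \cite[Section 5]{AFN}, we take $\bfphi=\tvu-\vu_B$ in \eqref{W5} and subtract the result from \eqref{W6}. Then we add \eqref{W4} with $\varphi=\frac12(|\tvu|^2-|\vu_B|^2)-h$, and the time integral of the identity
\[
\frac{\D}{\D t}\intO{P^*(h)}+\int_{\partial\Omega}P^*(h)\vu_B\cdot\vn\,\D S_x=\intO{\big[\tvr(\partial_th+\tvu\cdot\Grad h)+p(\tvr)\Div\tvu\big]}.
\]
The volume terms containing $\Grad\vu_B$ cancel. The boundary terms on the left combine to the integral of $(P(\vr)-h\vr+P^*(h))\vu_B\cdot\vn$. This function vanishes on $\Gamma_{\rm in}$ and is non--negative on $\Gamma_{\rm out}$. We are left with
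\begin{equation}\label{R2}
\begin{split}
&Y(\tau)-Y_0+\int_0^\tau\!\!\intO{\big[F(\Ds\vu)+F^*(\bS)-\bS:\Ds\tvu\big]}\dt\\
&\leq-\int_0^\tau\!\!\intO{\big[\vr\vv\otimes\vv:\Ds\tvu+\Pi\,\Div\tvu+\vr\vv\cdot\mathcal{M}+(\vr-\tvr)\mathcal{N}\big]}\dt-\int_0^\tau\!\!\int_{\Ov\Omega}\Ds\tvu:\D\fR\dt,
\end{split}
\end{equation}
where
\[
\Pi=p(\vr)-p(\tvr)-(\gamma-1)h_+(\vr-\tvr)=(\gamma-1)\big(P(\vr)-h_+\vr+P^*(h)\big).
\]

\medskip\noindent{\bf Step 2:}
Since $\gamma<3$, we have $0\leq\Pi\leq2(P(\vr)-h\vr+P^*(h))$. By \eqref{R1} and \eqref{W7}, the terms in \eqref{R2} containing $\vv\otimes\vv$, $\Pi$, and $\fR$ contribute at most $2\int_0^\tau\lambda Y\dt$ together. Also $F^*(\bS)-\bS:\Ds\tvu\geq-F(\Ds\tvu)$. Hence
\begin{equation}\label{R3}
\begin{split}
&Y(\tau)+\int_0^\tau\!\!\intO{\big[F(\Ds\vu)-F(\Ds\tvu)\big]}\dt\\
&\qquad\leq Y_0+2\int_0^\tau\lambda Y\dt-\int_0^\tau\!\!\intO{\big[\vr\vv\cdot\mathcal{M}+(\vr-\tvr)\mathcal{N}\big]}\dt .
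\end{split}
\end{equation}

\medskip\noindent{\bf Step 3:}
Let $h$, $\tvu$ be Lipschitz on a slightly larger time interval, and of class $C^1$ near $\partial\Omega$. We mollify them in $(t,x)$ and glue the result to the original functions near $\partial\Omega$ by a fixed cut--off. The approximations converge uniformly, their derivatives converge boundedly a.e., and they satisfy \eqref{R1} with $\lambda+o(1)$. No derivative is integrated against a defect measure in \eqref{R3}, so we may pass to the limit. We record the outcome.

\begin{Proposition}[{\bf Relative energy inequality}]\label{RP}
Let $h$, $\tvu$ be as in Step 3 and satisfy \eqref{R1} a.e. Then any dissipative solution satisfies \eqref{R3} for a.a.\ $\tau$.
\end{Proposition}

\section{Formation of vacuum}\label{V}

\subsection{The data}

Suppose $0\in\Omega$. Choose a background state $\vr_b$, $\vu_b$ of class $C^2$ on $R^3$, with
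\[
\min_{\Ov\Omega}\vr_b>0,\qquad\vu_b|_{\partial\Omega}=\vu_B,\qquad\vr_b|_{\Gamma_{\rm in}}=\vr_B .
\]
Let $\Ov{B(2r_0)}\subset\Omega$, and let $\chi\in C_c^\infty(B(2r_0))$ satisfy $0\leq\chi\leq1$ and $\chi=1$ on $B(r_0)$. The reference flow is
\[
h=\chi H+(1-\chi)P'(\vr_b),\qquad\tvu=\chi\vU+(1-\chi)\vu_b,
\]
and the initial data are its limit as $t\to0$:
\begin{equation}\label{V1}
P'(\vr_0)=\chi c_2|x|^{-2\ep}+(1-\chi)P'(\vr_b),\qquad\vu_0=\chi c_1|x|^{-1-\ep}x+(1-\chi)\vu_b .
\end{equation}
Thus $\vr_0\approx|x|^{-\ell\ep}$. By \eqref{S6}, the energy is finite and $\sqrt{\vr_0},\vu_0\in W^{1,2}(\Omega)$.

We work with $0<t\leq T_0<1$. The time $T_0$ will be decreased finitely many times, independently of the solution. First we require $\xi\geq\xi_s+1$ for $|x|\geq r_0$. Then, outside $B(r_0)$, we have $\tvr\approx1$, and $\mathcal{M}$, $\mathcal{N}$, $\Grad\tvu$, $\Grad^2\tvu$ are bounded. For $T_0$ small, \eqref{R1} therefore holds with $\lambda=\frac{3\alpha}{4t}$.

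The reference flow is singular at $t=0$. For this reason we \emph{translate the solution in time}, so that it starts at a small time $s>0$, and we apply \eqref{R3} on $(s,\tau)$. All times below are understood to lie in the life span of the solution. Let $Y_s$ be the relative energy of its initial data with respect to $[h(s),\tvu(s)]$.

For the data \eqref{V1}, Proposition \ref{SP}(b) gives $\E\lesssim|x|^{-(\ell+2)\ep}=|x|^{-\omega/\alpha}$ at time $s$. For $|x|>2s^\alpha$ we have $h(s)\approx P'(\vr_0)$, and the bounds on the time derivatives in Proposition \ref{SP}(c) give $\E\lesssim s^2|x|^{-(\omega+2)/\alpha}$. As $\omega<3\alpha<\omega+2$, we obtain
\begin{equation}\label{V2}
Y_s\lesssim s^{3\alpha-\omega}\qquad\mbox{for the data \eqref{V1}.}
\end{equation}

\subsection{The viscous term}

Let $\tilde\bS=\partial F(\Ds\tvu)$, and define the relative dissipation
\[
\cD(t)=t^{-q}\intO{A(t|\Grad\vv|)}.
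\]
Since $|\Ds\tvu|\lesssim1/t$, hypothesis \eqref{W2} and inequality \eqref{W3} applied to $t\vv$ yield
\begin{equation}\label{V3}
\intO{\big[F(\Ds\vu)-F(\Ds\tvu)\big]}\geq c\,\cD+\intO{\tilde\bS:\Grad\vv}.
\end{equation}
For comparison, the dissipation of the reference flow in the cavity is of order at most $t^{3\alpha-q}=t^{\kappa-1}$. We have to gain a power of $t$ over this quantity. Put
\[
\theta_0=\min\{\omega+1-q,\ q-1,\ 2-\kappa\}>0,\qquad N=q'+\frac\ell2+1,\qquad\theta=\frac{\theta_0}{2(N+1)} .
\]

\begin{Lemma}\label{VL}
For any $\eta>0$ there are $T_0$ and $C_\eta$ such that, for $t\leq T_0$,
\[
\Big|\intO{\tilde\bS:\Grad\vv}\Big|\leq\eta\,\cD+\frac\eta t\intO{\E}+C_\eta t^{\kappa-1+\theta}.
\]
\end{Lemma}

\begin{proof}
It is enough to get the estimate with $\eta$ replaced by a fixed multiple of $\eta$. The argument rests on the fact that $\tilde\bS$ is a spatially constant matrix $\bS_c$ in the cavity.

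Let $\sigma=t^\theta$. Choose $\psi=\psi(\xi)$ with $0\leq\psi\leq1$ and $|\psi'|\lesssim1/\sigma$. We require $\psi=0$ if $\xi\leq\sigma$ or $|\xi-\xi_s|\leq\sigma$, and $\psi=1$ if $\xi\geq2\sigma$ and $|\xi-\xi_s|\geq2\sigma$. Set
\[
\Sigma=\bS_c+\psi(\tilde\bS-\bS_c).
\]
The difference $\tilde\bS-\Sigma$ is bounded by $Ct^{1-q}$ and is supported in two shells of total volume $\lesssim\sigma t^{3\alpha}$. As $Cz\leq\eta A(z)+C_\eta$,
\[
\Big|\intO{(\tilde\bS-\Sigma):\Grad\vv}\Big|\leq\eta\,\cD+C_\eta\sigma t^{3\alpha-q}=\eta\,\cD+C_\eta t^{\kappa-1+\theta}.
\]

The field $\Sigma$ is Lipschitz and $\vv$ vanishes on $\partial\Omega$. It thus remains to estimate the integral of $|\Div\Sigma||\vv|$ over $\Omega_t=\Omega\cap{\rm supp}\,\psi$. On this set, \eqref{W2} and Proposition \ref{SP}(c) give
\[
|\Div\Sigma|\lesssim\frac g{|x|},\qquad g=\sigma^{-1}|x|^{(1-q)/\alpha},\qquad\tvr\gtrsim\sigma^{\ell/2}|x|^{-\ell\ep},\qquad p(\tvr)\gtrsim\sigma^{\ell/2+1}|x|^{-\omega/\alpha}.
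\]

Where $\vr\geq\tvr/2$, we use
\[
\frac{g|\vv|}{|x|}\leq\frac\eta t\E+C_\eta\frac{tg^2}{\tvr|x|^2}.
\]
Since $\alpha\ell\ep=\omega-2(1-\alpha)$, integration in polar coordinates yields
\[
\begin{split}
\int_{\Omega_t}\frac{tg^2}{\tvr|x|^2}\dx&\lesssim\sigma^{-N}t\int_{t^\alpha}^{{\rm diam}\,\Omega}r^{\ell\ep-2(q-1)/\alpha}\,\D r\\
&\lesssim\sigma^{-N}|\log t|\,t^{\kappa-1}\big(t^{2-\kappa}+t^{\omega+1-q}\big)\lesssim t^{\kappa-1+\theta}.
\end{split}
\]

Where $\vr<\tvr/2$, we have $\E\gtrsim p(\tvr)$. Put $\zeta=t|x|^{-1/\alpha}$, so that $t\lesssim\zeta\leq1$ on $\Omega_t$. We apply Young's inequality
\[
z_1z_2\leq\eta A(z_1)+C_\eta(z_2^2+z_2^{q'})
\]
with $z_1=t|\vv|/|x|$ and $z_2=t^{q-1}g=\sigma^{-1}\zeta^{q-1}$. As $q'\geq2$,
\[
\frac{g|\vv|}{|x|}\leq\eta t^{-q}A\Big(\frac{t|\vv|}{|x|}\Big)+C_\eta\sigma^{-q'}t^{-q}\zeta^{2(q-1)}.
\]
By \eqref{W3}, the integral of the first term is $\lesssim\eta\,\cD$. On the other hand, $\E/t\gtrsim\sigma^{\ell/2+1}t^{-1-\omega}\zeta^\omega$. The ratio of the second term to $\E/t$ is therefore at most
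\[
C_\eta\sigma^{-N}t^{\omega+1-q}\zeta^{2(q-1)-\omega}\lesssim C_\eta\sigma^{-N}\big(t^{\omega+1-q}+t^{q-1}\big),
\]
which is less than $\eta$ if $T_0$ is small.
\end{proof}

\subsection{Stability of the cavity}

In $B(r_0)$ we have $\mathcal{M}=0$ and $(\vr-\tvr)\mathcal{N}\geq0$, by Proposition \ref{SP}(a). Outside $B(r_0)$ we have $\tvr\approx1$, whence $\vr|\vv|+|\vr-\tvr|\lesssim\sqrt\E+\E$. Consequently, for $T_0$ small,
\[
-\intO{\big[\vr\vv\cdot\mathcal{M}+(\vr-\tvr)\mathcal{N}\big]}\leq\frac\eta tY+C_\eta t\leq\frac\eta tY+C_\eta t^{\kappa-1+\theta}.
\]
By \eqref{S6} and \eqref{S7}, we can fix $\eta$ smaller than half the constant in \eqref{V3}, and such that
\begin{equation}\label{V4}
\Lambda\equiv\tfrac32\alpha+2\eta<3\alpha-\omega<\kappa .
\end{equation}
Combining \eqref{R3}, \eqref{V3}, and Lemma \ref{VL}, we find, with a new constant $c>0$,
\[
Y(\tau)+c\int_s^\tau\cD\dt\leq Y_s+\int_s^\tau\Big(\frac\Lambda tY+Ct^{\kappa-1+\theta}\Big)\dt .
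\]
Gronwall's lemma gives
\[
Y(\tau)+c\int_s^\tau\cD\dt\leq Y_s\Big(\frac\tau s\Big)^\Lambda+C\tau^{\kappa+\theta}\qquad\mbox{for a.a. }s<\tau<T_0 .
\]

Let $\tau_1\in(0,T_0/4)$ be given. By \eqref{V2} and \eqref{V4}, there is $s<\tau_1$ such that
\begin{equation}\label{V5}
Y_s<s^\Lambda\tau_1^{\kappa+\theta-\Lambda}
\end{equation}
for the data \eqref{V1}. The functions $h(s)$ and $\tvu(s)$ are bounded, so $Y_s$ depends continuously on $(\vr_0,\sqrt{\vr_0}\vu_0)\in L^\gamma\times L^2$. Hence \eqref{V5} holds in a neighborhood of the data \eqref{V1}. Every dissipative solution with data in this neighborhood satisfies
\begin{equation}\label{V6}
Y(\tau)+\int_s^\tau\cD\dt\lesssim\tau^{\kappa+\theta}\qquad\mbox{for a.a. }\tau_1<\tau<T_0,
\end{equation}
with a constant independent of $\tau_1$ and $s$. Since $P(\vr)\leq2\E+P^*(2h)$ and $P^*(2h)\lesssim|x|^{-\omega/\alpha}$, we also have $\|\vr(\tau)\|_{L^\gamma}\lesssim1$ for these $\tau$.

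We now measure the deviation from the reference velocity in the cavity by
\[
J(t)=t^{-3\alpha}\int_{B(t^\alpha)}\Big(|\Grad\vv|+\frac{|\vv|}{t^\alpha}\Big)\dx .
\]
For $0<\mu\leq1$ we have $z\leq\mu+2A(z)/\mu$. Taking $\mu=t^{\theta/2}$ and using \eqref{W3}, we get
\[
J(t)\lesssim t^{\theta/2-1}+t^{-\kappa-\theta/2}\cD(t).
\]
Summation of \eqref{V6} over the intervals $(2^{-j-1}\tau,2^{-j}\tau)\cap(\tau_1,\tau)$ yields the key estimate
\begin{equation}\label{V7}
\int_{\tau_1}^\tau J\dt\lesssim\tau^{\theta/2}.
\end{equation}

\subsection{The cavity is empty}

Suppose now that the solution is renormalized. Let $b$ be smooth and non--decreasing, with $b=0$ on $[0,\frac12]$ and $b=1$ on $[1,\infty)$. For $\nu>0$ put
\[
\beta(t,z)=b(t^{3\alpha}z/\nu).
\]
On a compact time interval, $\partial_z\beta$ is a $C^1$ limit of finite sums of products $a_i(t)b_i'(z)$, with all $b_i'$ supported in a fixed compact set. Hence \eqref{W8} extends to $\beta=\beta(t,\vr)$, with the explicit time derivative of $\beta$ as a source. This derivative is $\frac{3\alpha}t\vr\,\partial_z\beta$, and $\Div\tvu=\frac{3\alpha}t$ in the cavity. Therefore
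\[
\partial_t\big[\beta(t,\vr)\big]+\Div(\beta\vu)=\beta\,\Div\vu-\vr\,\partial_z\beta\;\Div\vv\qquad\mbox{for }|x|<t^\alpha .
\]
The functions $\beta$ and $z\partial_z\beta$ are bounded independently of $\nu$.

For $0<\mu<1$ choose $\phi\in C_c^\infty(B(1))$ with $0\leq\phi\leq1$, $\phi=1$ on $B(1-\mu)$, and $|\nabla\phi|\lesssim1/\mu$. The test function $\varphi=t^{-3\alpha}\phi(x/t^\alpha)$ satisfies $\partial_t\varphi+\Div(\varphi\tvu)=0$. Thus
\[
\frac{\D}{\D t}\intO{\beta\varphi}=\intO{\big[\beta\vv\cdot\Grad\varphi+(\beta-\vr\,\partial_z\beta)\varphi\,\Div\vv\big]}\lesssim\frac{J(t)}\mu .
\]
For a.a.\ $t\in(\tau_1,2\tau_1)$, the bound $b(z)\leq2z$ and H\"older's inequality give
\[
\intO{\beta\varphi}\leq\frac2\nu\int_{B(t^\alpha)}\vr\dx\lesssim\frac{\tau_1^{3\alpha(1-1/\gamma)}}\nu .
\]
We integrate from such a time to $\tau$ and use \eqref{V7}. For a.a.\ $\tau\in(2\tau_1,T_0)$, and simultaneously for all rational $\mu$ and $\nu$, we obtain
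\[
\tau^{-3\alpha}\Big|\big\{x\in B(\tau^\alpha):\ \tau^{3\alpha}\vr(\tau,x)\geq\nu\big\}\Big|\lesssim\mu+\frac{\tau^{\theta/2}}\mu+\frac{\tau_1^{3\alpha(1-1/\gamma)}}\nu .
\]
Given $\delta>0$, take $\mu\approx\tau^{\theta/4}$ and $\frac12\delta\tau^{3\alpha}<\nu<\delta\tau^{3\alpha}$. With $\vartheta=\theta/4$,
\begin{equation}\label{V8}
\Big|\big\{x\in B(\tau^\alpha):\ \vr(\tau,x)>\delta\big\}\Big|\leq C\tau^{3\alpha+\vartheta}+\frac C\delta\tau_1^{3\alpha(1-1/\gamma)} .
\end{equation}

Choose $\tau_1<\delta/2$ so small that the last term is below $\delta$, and return to the original time $t=\tau-s$. If $\delta<t<T_*\equiv T_0/2$, then $2\tau_1<\tau<T_0$ and $t\leq\tau\leq2t$. So \eqref{V8} gives estimate \eqref{V10} below. The data \eqref{V1} belong to the neighborhood obtained for every $\delta$, and letting $\delta\to0$ gives \eqref{V9}. This establishes our main result.

\begin{Theorem}[{\bf Inevitable vacuum}]\label{VT}
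Let $\Omega\subset R^3$ be a bounded Lipschitz domain containing the origin, and let $p$, $F$ satisfy \eqref{W1}, \eqref{W2}. The data \eqref{V1} have finite energy and satisfy
\[
\inf_\Omega\vr_0>0,\qquad\sqrt{\vr_0}\in W^{1,2}(\Omega),\qquad\vu_0\in W^{1,2}(\Omega;R^3).
\]
There are $\alpha\in(\frac23,1)$ and $\vartheta,C,T_*>0$ with the following properties.
\begin{itemize}
\item[(i)] Every renormalized dissipative solution in $(0,T)\times\Omega$ with these data satisfies
\begin{equation}\label{V9}
\Big|\big\{x\in B(t^\alpha):\ \vr(t,x)>0\big\}\Big|\leq Ct^\vartheta|B(t^\alpha)|\qquad\mbox{for a.a. }0<t<\min\{T,T_*\}.
\end{equation}
In particular, its vacuum set has positive measure for a.a.\ small $t>0$.
\item[(ii)] For any $\delta>0$ there is a neighborhood of $(\vr_0,\sqrt{\vr_0}\vu_0)$ in $L^\gamma\times L^2$ such that every renormalized dissipative solution with data in it satisfies
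\begin{equation}\label{V10}
\Big|\big\{x\in B(t^\alpha):\ \vr(t,x)>\delta\big\}\Big|\leq Ct^\vartheta|B(t^\alpha)|+\delta\qquad\mbox{for a.a. }\delta<t<\min\{T,T_*\}.
\end{equation}
\end{itemize}
If $q\geq\frac{3\gamma}{3\gamma-2}$, in particular if $q=2$ and $\gamma\geq\frac43$, both statements hold for all dissipative solutions, by Theorem \ref{NT}.
\end{Theorem}

To describe how common this behavior is, take $\vu_B=0$ and fix $T>0$. Let $\mathcal{X}$ be the complete metric space of pairs $(\vr_0,\sqrt{\vr_0}\vu_0)\in L^\gamma(\Omega)\times L^2(\Omega;R^3)$ with $\vr_0\geq1$.

\begin{Corollary}[{\bf Density and genericity}]\label{VC}
Let $p$, $F$ satisfy \eqref{W1}, \eqref{W2}.
\begin{itemize}
\item[(i)] For a dense set of data in $\mathcal{X}$, every renormalized dissipative solution has a vacuum set of positive measure for a.a.\ small $t>0$.
\item[(ii)] Let $\Phi:[0,\infty)\to[0,\infty]$ be non--increasing, with $\Phi(z)\to\infty$ as $z\to0$. For a residual set of data in $\mathcal{X}$, every renormalized dissipative solution satisfies
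\[
\int_0^\tau\!\!\intO{\Phi(\vr)}\dt=\infty\qquad\mbox{for all }0<\tau\leq T .
\]
\end{itemize}
\end{Corollary}

\begin{proof}
Smooth states with $\vr_b\geq1$ and $\vu_b\in C_c^\infty(\Omega;R^3)$ are dense in $\mathcal{X}$. For $r_0$ small, the data \eqref{V1} satisfy $\vr_0\geq1$, and they converge to the background state in $\mathcal{X}$ as $r_0\to0$. This gives (i).

For an integer $n>1/T$, let $O_n$ be the interior of the set of data for which all renormalized dissipative solutions satisfy $\int_0^{1/n}\intO{\Phi(\vr)}\dt>n$. Consider data of the form \eqref{V1}. By \eqref{V10}, all solutions with sufficiently close data have $\vr\leq\delta$ on a subset of $(0,1/n)\times\Omega$ whose measure is bounded below independently of small $\delta$. As $\Phi(\delta)\to\infty$, the data \eqref{V1} belong to $O_n$. Thus each $O_n$ is open and dense, and (ii) holds on their intersection.
\end{proof}

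\section{Concluding remarks}\label{D}

Theorem \ref{VT} applies to the weak solutions of \cite{Li,FNP} for $\gamma<3$. For $q\geq\frac{3\gamma}{3\gamma-2}$ it also applies to the dissipative solutions of \cite{AFN}. In these cases global solutions exist, and none of them is free of vacuum. This includes Newtonian gases with $\gamma=\frac53$ and $\gamma=\frac75$. For the remaining parameters, the theorem covers any renormalized solution, but we do not assert that one exists.

For $\ep=\ep_*$, the singular part of \eqref{V1} is invariant under the scaling of the Navier--Stokes system. Our data are only slightly more singular, as $\ep-\ep_*$ may be arbitrarily small. The inequality $\omega>1$ says that pressure and inertia dominate the viscous stress near the cavity. The inequality $\omega<\frac32\alpha$ says that the energy of the core vanishes faster, as $t\to0$, than errors can be amplified. The latter is the main reason for the restriction $\gamma<3$.

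The data \eqref{V1} can be approximated by smooth data with a common lower bound on the density, and with $\sqrt{\vr_0}$, $\vu_0$ bounded in $W^{1,2}$. Theorem \ref{VT}(ii) then shows that these bounds do not control $\int_0^T\intO{\Phi(\vr)}\dt$ for any $\Phi$ as in Corollary \ref{VC}, not even for smooth data. Whether a single smooth initial state with positive density leads to exact vacuum is not decided here. Our argument also says nothing about vacuum in two dimensions, or about the persistence of the cavity for large times.

\section{Appendix}

It remains to prove the Hardy inequality used in \eqref{W3}.

\begin{Lemma}
For any $\vv\in W^{1,q}_0(\Omega;R^3)$,
\[
\intO{A\Big(\frac{|\vv|}{|x|}\Big)}\leq4\intO{A(|\Grad\vv|)}.
\]
\end{Lemma}

\begin{proof}
By density and Fatou's lemma, we may assume $\vv\in C_c^\infty(R^3;R^3)$. Integration along rays gives
\[
\frac{|\vv(x)|}{|x|}\leq\int_1^\infty|\Grad\vv(kx)|\,\D k .
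\]
We apply Jensen's inequality for the probability measure $\frac12k^{-3/2}\D k$ on $(1,\infty)$. Since $A(2k^{3/2}z)\leq4k^3A(z)$,
\[
A\Big(\frac{|\vv(x)|}{|x|}\Big)\leq2\int_1^\infty k^{3/2}A(|\Grad\vv(kx)|)\,\D k .
\]
Integration over $R^3$ produces the factor $2\int_1^\infty k^{-3/2}\,\D k=4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFN} A.~Abbatiello, E.~Feireisl, and A.~Novotn\'y. Generalized solutions to models of compressible viscous fluids. arXiv:1912.12896, 2019.

\bibitem{ADSW} I.~Akramov, T.~D\c{e}biec, J.~Skipper, and E.~Wiedemann. Energy conservation for the compressible Euler and Navier--Stokes equations with vacuum. arXiv:1808.05029, 2018.

\bibitem{BrCiDi} D.~Breit, A.~Cianchi, and L.~Diening. Trace-free Korn inequalities in Orlicz spaces. {\em SIAM J. Math. Anal.}, {\bf 49}:2496--2526, 2017.

\bibitem{BCD} E.~Bru\`e, M.~Colombo, and C.~De~Lellis. Positive solutions of transport equations and classical nonuniqueness of characteristic curves. {\em Arch. Ration. Mech. Anal.}, {\bf 240}:1055--1090, 2021.

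\bibitem{BCK} E.~Bru\`e, M.~Colombo, and A.~Kumar. Sharp nonuniqueness in the transport equation with Sobolev velocity field. Preprint, 2024.

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions. Ordinary differential equations, transport theory and Sobolev spaces. {\em Invent. Math.}, {\bf 98}:511--547, 1989.

\bibitem{FJN} E.~Feireisl, B.~J.~Jin, and A.~Novotn\'y. Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier--Stokes system. {\em J. Math. Fluid Mech.}, {\bf 14}:717--730, 2012.

\bibitem{FN} E.~Feireisl and A.~Novotn\'y. Weak-strong uniqueness property for models of compressible viscous fluids near vacuum. arXiv:2103.16622, 2021.

\bibitem{FNP} E.~Feireisl, A.~Novotn\'y, and H.~Petzeltov\'a. On the existence of globally defined weak solutions to the Navier--Stokes equations. {\em J. Math. Fluid Mech.}, {\bf 3}:358--392, 2001.

\bibitem{GJW} S.~S.~Ghoshal, A.~Jana, and E.~Wiedemann. Weak-strong uniqueness for the isentropic Euler equations with possible vacuum. arXiv:2103.16560, 2021.

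\bibitem{He} L.~I.~Hedberg. On certain convolution inequalities. {\em Proc. Amer. Math. Soc.}, {\bf 36}:505--510, 1972.

\bibitem{Ho} D.~Hoff. Spherically symmetric solutions of the Navier--Stokes equations for compressible, isothermal flow with large, discontinuous initial data. {\em Indiana Univ. Math. J.}, {\bf 41}:1225--1302, 1992.

\bibitem{HS} D.~Hoff and J.~Smoller. Non-formation of vacuum states for compressible Navier--Stokes equations. {\em Comm. Math. Phys.}, {\bf 216}:255--276, 2001.

\bibitem{HPZ} G.~Hong, H.~Peng, and C.~Zhu. Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier--Stokes system on tori for $\gamma>4/3$. arXiv:2611.25843, 2026.

\bibitem{Hu} C.~Hunter. On the collapse of an empty cavity in water. {\em J. Fluid Mech.}, {\bf 8}:241--263, 1960.

\bibitem{JT} H.~K.~Jenssen and C.~Tsikkou. Non-isentropic cavity flow for the multi-d compressible Euler system. arXiv:2509.16435, 2025.

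\bibitem{Ki} J.~Kim. On smooth self similar solution to compressible Euler equation with physical vacuum. arXiv:2608.30443, 2026.

\bibitem{La} R.~B.~Lazarus. Self-similar solutions for converging shocks and collapsing cavities. {\em SIAM J. Numer. Anal.}, {\bf 18}:316--371, 1981.

\bibitem{Li} P.-L.~Lions. {\em Mathematical topics in fluid mechanics, Vol.~2, Compressible models}. Oxford University Press, 1998.

\bibitem{LZ} Y.~Liu and P.~Zhang. Compactness from fractional momentum bounds and weak solutions of the compressible Navier--Stokes equations. arXiv:2611.27830, 2026.

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski, and J.~Szeftel. On the implosion of a compressible fluid I, II. {\em Ann. of Math.}, {\bf 196}:567--778 and 779--889, 2022.

\bibitem{NP} A.~Novotn\'y and M.~Pokorn\'y. Continuity equation and vacuum regions in compressible flows. arXiv:1902.03329, 2019.

\bibitem{XY} Z.~Xin and H.~Yuan. Vacuum state for spherically symmetric solutions of the compressible Navier--Stokes equations. {\em J. Hyperbolic Differ. Equ.}, {\bf 3}:403--442, 2006.

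\end{thebibliography}

\end{document}
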